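# Stable links and continuous first integrals of generic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thom conjectured that a generic dynamical system has no continuous first integral, that is, no continuous invariant function which is non-constant on every open set. We prove this for $C^1$-generic diffeomorphisms of closed manifolds of any dimension, assuming nothing about the function beyond continuity. In fact, every continuous invariant function is locally constant off the boundary of the chain recurrent set. For generic homeomorphisms in dimension at least two, every such function is constant.

**Contents.** 1 Introduction · 2 Invariant functions and links · 3 Links in a prescribed direction · 4 Chains of links · 5 First integrals and recurrence · A Estimates for strings

## 1 Introduction

A conserved quantity confines the orbits of a dynamical system to its level sets. In an unpublished manuscript Thom asserted that generic systems have no such quantities, cf. [7].

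Let $M$ be a closed, connected, smooth manifold of dimension $n$. An *invariant function* of a homeomorphism $f$ of $M$ is a continuous function $F\colon M\to\mathbb R$ with $F\circ f=F$. As in [7, Sect. 1], a *first integral* is an invariant function that is not constant on any nonempty open set. Thom's conjecture states that a $C^r$-generic system has no first integral. It was posed for vector fields, and its form for diffeomorphisms is studied in [10].

The chain recurrent set $\mathsf{CR}(f)$ divides the problem in two. For generic $f$, an invariant function is constant on each chain class by a theorem of Bonatti and Crovisier [3]. Outside $\mathsf{CR}(f)$ its value is determined twice, once by the future of the orbit and once by its past. We show that generically these two determinations agree only for locally constant functions.

**Theorem A.** (Thm. 5.1) *For a generic $f\in\mathrm{Diff}^1(M)$, every invariant function is locally constant on the open and dense set $M\smallsetminus\partial\,\mathsf{CR}(f)$. In particular, $f$ has no first integral.*

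This settles Thom's conjecture for diffeomorphisms in the $C^1$ topology. The result carries over to an open class of flows.

**Theorem B.** (Thm. 5.3) *A generic $C^1$ vector field with a global cross-section has no first integral.*

A function that is locally constant on an open and dense set may still be a devil's staircase. Theorem A shows where such a function would have to grow. A chain class is *aperiodic* if it contains no periodic point.

**Theorem C.** (Thm. 5.2) *Let $F$ be an invariant function of a generic $f\in\mathrm{Diff}^1(M)$. For all but countably many $t\in F(M)$, the level set $F^{-1}(t)$ is a union of aperiodic classes, one of which has topological dimension $n-1$.*

In the $C^0$ topology no staircase survives.

**Theorem D.** (Thm. 5.4) *If $n\ge2$, then every invariant function of a generic homeomorphism of $M$ is constant.*

The proofs use *links*: pairs of points whose forward, or backward, orbits come arbitrarily close in the sense of Definition 2.2. An invariant function takes equal values at the two ends of a link. Every wandering point starts links of all small sizes, because its neighborhoods lose volume under iteration. By a Baire argument, links at generic points persist under perturbation.

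The difficulty is that the direction of a link is not under our control. Since $F$ has no prescribed modulus of continuity, approximate links are of no use either. In Section 3 we show that a $C^1$-small perturbation produces an exact link pointing into any prescribed half-space. In Section 4 we join forward and backward links into a chain between two given open sets.

Peixoto [16] proved Thom's conjecture in the $C^1$ topology for first integrals of class $C^n$. Bewley, Mañé and Hurley extended this to the $C^r$ topologies, cf. [10] and the account in [7]. Cresson, Daniilidis and Shiota [7] treated Lipschitz first integrals that are definable in an o-minimal structure, up to a change of coordinates. All of these proofs rest on a version of Sard's theorem.

For continuous functions the known argument is a count: there are no non-constant invariant functions if the nonwandering set is a countable union of transitive sets, cf. [13]. According to [2, Thm. A] this holds generically far from homoclinic tangencies. It does not hold in general, since for $n\ge3$ there are locally generic diffeomorphisms with uncountably many aperiodic classes [5].

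Several of our tools have antecedents. Joining points by alternating forward and backward legs, with local perturbations at the corners, is the method of Dolgopyat and Wilkinson [8] for accessibility. There the legs lie in invariant foliations, which are not available here. Lemma A.1 is a variant of Mañé's device of turning vectors in the absence of domination [14]. Spreading a perturbation over many iterates goes back to Pugh [17], and perturbations along wandering orbits are central in [4].

We do not prove Thom's conjecture for vector fields without a cross-section. Nor do we prove the stronger assertion that all invariant functions of a $C^1$-generic system are constant, cf. [15, Conj. 1]. See Section 5.4.

## 2 Invariant functions and links

In this section $\mathcal G$ is either $\mathrm{Homeo}(M)$ or $\mathrm{Diff}^1(M)$. Both are Polish groups. We fix a Riemannian metric and write $B(x,r)$ for open metric balls.

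### 2.1 Trapping regions

An open set $U$ is a *trapping region* for $f$ if $f(\operatorname{cl}U)\subset U$. We use two facts from Conley's theory [6].

**(i)** Every $p\notin\mathsf{CR}(f)$ lies in $U\smallsetminus f(\operatorname{cl}U)$ for some trapping region $U$. Indeed, take for $f(U)$ the set of endpoints of $\varepsilon$-pseudo-orbits starting at $p$, with $\varepsilon$ small.

**(ii)** The space of chain classes, with the quotient topology, is compact, metrizable and zero-dimensional, cf. also [11, Thm. A]. In particular, a connected subset of $\mathsf{CR}(f)$ lies in one class.

**Definition 2.1.** A *wandering ball* for $f$ is an open set $B$, identified by a smooth chart with $\{z\in\mathbb R^n\mid |z|<5\}$, such that $\operatorname{cl}B\subset U\smallsetminus f(\operatorname{cl}U)$ for some trapping region $U$. Its *core* is $B'=\{|z|<1\}$.

The sets $f^j(\operatorname{cl}B)$, $j\in\mathbb Z$, are pairwise disjoint. A wandering ball for $f$ is also one for $f^{-1}$, with trapping region $M\smallsetminus f(\operatorname{cl}U)$. By (i), the cores cover $M\smallsetminus\mathsf{CR}(f)$.

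### 2.2 Links

**Definition 2.2.** For $x\in M$ let $\mathsf L_f(x)$ be the set of points $y$ for which there exist $y_k\to y$ and $j_k\to\infty$ with $d(f^{j_k}x,f^{j_k}y_k)\to0$. The pair $(x,y)$ is called a *link*.

Note that $f(\mathsf L_f(x))=\mathsf L_f(fx)$.

**Lemma 2.3.** *Let $W$ be an open neighborhood of $x$ whose forward iterates are pairwise disjoint. Then $\mathsf L_f(x)\cap\partial W\ne\varnothing$.*

*Proof.* The volumes of the sets $f^j(W)$ are summable, so they tend to zero. Hence the distance from $f^jx$ to the complement of $f^j(W)$ tends to zero. This distance is attained at a point $f^jy_j$ with $y_j\in\partial W$. Any limit point of $(y_j)$ lies in $\mathsf L_f(x)$. ∎

### 2.3 Stable links

**Definition 2.4.** Let $g\in\mathcal G$. We write $x\rightsquigarrow_g y$ if for every neighborhood $Y$ of $y$ there are neighborhoods $X$ of $x$ and $\mathcal V$ of $g$ with the following property: for generic $g'\in\mathcal V$, every invariant function $F$ of $g'$ satisfies $F(X)\subset F(Y)$.

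This relation is transitive, it is the same for $g$ and $g^{-1}$, and $x\rightsquigarrow_g g^jx$ for all $j\in\mathbb Z$.

Fix a countable family $\mathcal K$ of closed balls containing a neighborhood basis of every point. For $K\in\mathcal K$ define
$$\mathcal E_K=\Bigl\{(g,x)\in\mathcal G\times M\ \Big|\ \liminf_{j\to\infty}\operatorname{dist}\bigl(g^jx,g^j(K)\bigr)=0\Bigr\},\qquad \mathcal O_K=\operatorname{int}\operatorname{cl}\mathcal E_K .$$
The set $\mathcal E_K$ is a $G_\delta$. Therefore $\mathcal O_K\smallsetminus\mathcal E_K$ is meager, and $\mathcal E_K\smallsetminus\mathcal O_K$ is nowhere dense.

Call $x$ *regular* for $f$ if none of the pairs $(f,f^Tx)$ and $(f^{-1},f^{-T}x)$, $T\ge0$, lies in any of the sets $\mathcal E_K\smallsetminus\mathcal O_K$. The pairs $(f,x)$ with this property are residual in $\mathcal G\times M$. By the Kuratowski–Ulam theorem [12, 8.41] there is a residual set $\mathcal R_0\subset\mathcal G$ such that every $f\in\mathcal R_0$ has a dense set of regular points.

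The next lemma says that links at regular points are stable, even after a large change of $f$ away from a trapping region.

**Lemma 2.5.** *Let $U$ be a trapping region for $f$, let $x\in U$ be regular, and let $T\ge0$. Suppose that $g\in\mathcal G$ equals $f$ on a neighborhood of $f^T(\operatorname{cl}U)$. Then $f^Tx\rightsquigarrow_g y$ for every $y\in\mathsf L_f(f^Tx)\cap f^T(U)$.*

*Proof.* Put $U_T=f^T(U)$. Given a neighborhood $Y$ of $y$, choose $K\in\mathcal K$ with $y\in\operatorname{int}K$ and $K\subset Y\cap U_T$. Then $(f,f^Tx)\in\mathcal E_K$, and by regularity $(f,f^Tx)\in\mathcal O_K$. Choose open neighborhoods $\mathcal V_0$ of $f$ and $X\subset U_T$ of $f^Tx$ with $\mathcal V_0\times X\subset\mathcal O_K$. By the Kuratowski–Ulam theorem, for generic $f'\in\mathcal V_0$ we have $(f',x')\in\mathcal E_K$ for a dense set of $x'\in X$.

The map $g'\mapsto f'=f\circ g^{-1}\circ g'$ is a homeomorphism of $\mathcal G$ that takes $g$ to $f$. For $g'$ near $g$ we have $f'=g'$ on $U_T$ and $g'(U_T)\subset U_T$. Hence, for generic $g'$ near $g$, we have $(g',x')\in\mathcal E_K$ for a dense set of $x'\in X$.

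Let $F$ be an invariant function of such a $g'$. Uniform continuity gives $F(x')\in F(K)$ for these $x'$. Since $F(K)$ is closed, $F(X)\subset F(K)\subset F(Y)$. ∎

**Definition 2.6.** A map $f\in\mathcal G$ has the *joining property* if the following holds. For every wandering ball $B$, all nonempty open sets $V_0,V_1\subset B'$ and every neighborhood $\mathcal U$ of $f$, there exist $g\in\mathcal U$, $x\in V_0$ and $y\in V_1$ with $x\rightsquigarrow_g y$.

**Proposition 2.7.** *Suppose that every $f\in\mathcal R_0$ has the joining property. Then, for generic $f\in\mathcal G$, every invariant function is locally constant on $M\smallsetminus\mathsf{CR}(f)$.*

*Proof.* Let $V_0,V_1$ belong to a countable basis of $M$. Say that $g$ *joins* them if $F(V_0)\cap F(V_1)\neq\varnothing$ for every invariant function $F$ of $g$. Let $\mathcal J(V_0,V_1)$ be the union of all open subsets of $\mathcal G$ in which the generic element joins $V_0$ and $V_1$. Since $\mathcal G$ is second countable, the generic element of $\mathcal J(V_0,V_1)$ joins them.

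Remove from $\mathcal R_0$, for all pairs, the boundary of $\mathcal J(V_0,V_1)$ and the elements of $\mathcal J(V_0,V_1)$ that do not join $V_0$ and $V_1$. What remains is residual.

Let $f$ lie in this set, and let $V_0,V_1$ be basic sets in the core $B'$ of a wandering ball. The joining property gives $f\in\operatorname{cl}\mathcal J(V_0,V_1)$. So $f\in\mathcal J(V_0,V_1)$, and $f$ joins $V_0$ and $V_1$. Shrinking $V_0$ and $V_1$ to any two points of $B'$ shows that every invariant function is constant on $B'$. ∎

## 3 Links in a prescribed direction

**In Sections 3 and 4 we take $\mathcal G=\mathrm{Diff}^1(M)$.**

We denote by $\mathcal N$ a ball around the identity for a uniform distance on 1-jets. A finite product of elements of $\mathcal N$ with disjoint supports lies in $\mathcal N$. The usual bump function construction gives $\delta_0\in(0,1)$ with the following property.

**(P)** If $w,w'\in T_xM$ satisfy $|w|,r\le\delta_0$ and $|w'-w|\le\delta_0r$, then some $h\in\mathcal N$ supported in $\exp_x\{w''\mid|w''-w|<r\}$ maps $\exp_xw$ to $\exp_xw'$.

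**Proposition 3.1.** *Given $f$ and $\mathcal N$, there are constants $0<c<1<\Lambda$ with the following property. Let $W$ be an open set whose forward iterates are pairwise disjoint, and let $Z\subset W$ be compact. If $R>0$ is sufficiently small, then for every $x\in Z$ and every unit covector $\lambda$ at $x$ there exist $v\in T_xM$, $T\ge0$ and $h\in\mathcal N$ such that*

**(i)** *$cR\le\lambda(v)\le R$ and $|v|<\Lambda R$;*

**(ii)** *$h$ is supported in $\bigcup_{0\le j<T}f^j\bigl(B(x,\Lambda R)\bigr)$ and fixes the orbit of $x$;*

**(iii)** *$(f\circ h)^T(\exp_xv)\in\mathsf L_f(f^Tx)$.*

It is essential that $c$ and $\Lambda$ do not depend on $W$ and $Z$. The proof occupies the rest of this section.

### 3.1 Coordinates along an orbit

Let $C\ge2$ bound $\|Df^{\pm1}\|$, and put $x_j=f^jx$. Choose orthonormal coordinates $w=(u,t)\in\mathbb R^{n-1}\times\mathbb R$ on $T_{x_j}M$ in which $Df^j(\ker\lambda)=\{t=0\}$, with $t=\lambda$ for $j=0$. With suitable signs, $A_j=Df^{-1}(x_{j+1})$ has the form
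$$A_j(u,t)=\beta_j\,(E_ju+tq_j,\ t),\qquad C^{-1}\le\beta_j\le C,\quad \|E_j\|,|q_j|\le C^2. \tag{3.1}$$
For $i\le j$ write $A_{i,j}=A_i\cdots A_{j-1}$, and define $E_{i,j}$ and $\beta_{i,j}$ in the same way. The *slope* of $(u,t)$ is $u/t$. We write $t(w)$ for the last coordinate of $w$, and $\mathcal C(\nu)$ for the cone $\{|u|\le\nu t\}$.

**Definition 3.2.** An *$\varepsilon$-string* is a sequence $w_j,w_{j-1},\dots,w_i$ with $w_k\in T_{x_k}M$ and $|w_k-A_kw_{k+1}|\le\varepsilon|w_{k+1}|$.

Put $\Phi_j=\exp_{x_j}^{-1}\circ f^{-1}\circ\exp_{x_{j+1}}$. For every $\varepsilon>0$ there is $\eta>0$, independent of $x$ and $j$, such that $\|D\Phi_j-A_j\|\le\varepsilon$ on the closed ball of radius $\eta$. Backward orbits under the maps $\Phi_j$ are therefore $\varepsilon$-strings as long as they stay in these balls. So are differences of two such orbits.

Put $\delta=\delta_0/8C$, and let $\ell$ and $\kappa$ be given by Lemma A.1. Define
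$$\tau=\inf\{i\ge0\mid\|E_{i,i+\ell}\|>\tfrac12\}\in\mathbb N\cup\{\infty\}.$$
Up to time $\tau$ the estimates of Lemma A.2 hold, with constants $\Gamma$ and $C_1$ that depend only on $C$ and $\ell$.

Finally, set
$$\omega(r)=\sup\{\operatorname{vol}f^j(B(x,r))\mid j\ge0,\ x\in Z\}.$$
Then $\omega(r)\to0$ as $r\to0$. Indeed, for small $r$ the balls lie in $W$, and $\operatorname{vol}f^j(W)\to0$, so only finitely many $j$ matter.

### 3.2 The case $\tau=\infty$

In this case no perturbation is needed. By Lemma A.2(ii) there are $1\le\nu_1$, $2\nu_1\le\nu_2$ and $\varepsilon>0$ with the following property: $\varepsilon$-strings that start in $\mathcal C(0)$ stay in $\mathcal C(\nu_1)$, and those that start in $\mathcal C(2\nu_1)$ stay in $\mathcal C(\nu_2)$. Let $\eta$ correspond to $\varepsilon$, and put $\eta'=\eta/(1+\nu_2)$.

Fix $k\ge1$. For $s\ge0$ let $w_k=(0,s)$ and $w_i=\Phi_i(w_{i+1})$. Increase $s$ from zero until equality first occurs in one of the conditions
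$$t(w_0)\le R,\qquad |w_i|\le\eta'\quad(0\le i\le k). \tag{3.2}$$
For this value of $s$ write $t_i=t(w_i)$. We have $w_i\in\mathcal C(\nu_1)$ for all $i$.

For $0\le i\le k$ consider
$$\Delta_i=\{z\mid z\in\mathcal C(2\nu_1),\ w_i-z\in\mathcal C(2\nu_1)\}.$$
This set contains the ball of radius $t_i/6$ around $w_i/2$. Let $z_i\in\Delta_i$, and put $z_m=\Phi_m(z_{m+1})$ for $m<i$. By downward induction, $(z_m)$ and $(w_m-z_m)$ are $\varepsilon$-strings in $\mathcal C(\nu_2)$. Indeed, this gives $0\le t(z_m)\le t_m$, hence $|z_m|\le(1+\nu_2)t_m\le\eta$, which allows the next step.

In particular $|z_0|\le(1+\nu_2)R$. Thus
$$\exp_{x_i}\Delta_i\subset f^i\bigl(B(x,(2+\nu_2)R)\bigr).$$
Comparing volumes yields
$$t_i^{\,n}\le\mathrm{const}\cdot\omega\bigl((2+\nu_2)R\bigr),\qquad t_k^{\,n}\le\mathrm{const}\cdot\operatorname{vol}f^k(W).$$
For small $R$ the first bound gives $|w_i|<\eta'$ for all $i$. So the equality in (3.2) is $t(w_0)=R$.

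We have found vectors $v_k=w_0\in\mathcal C(\nu_1)$ with $\lambda(v_k)=R$. By the second bound, $d(f^k\exp_xv_k,x_k)=t_k\to0$. A limit point $v$ of $(v_k)$ satisfies $\lambda(v)=R$, $|v|\le(1+\nu_1)R$ and $\exp_xv\in\mathsf L_f(x)$. Take $T=0$ and $h=\mathrm{id}$.

### 3.3 The case $\tau<\infty$

Choose $\gamma>0$ with $(e^\gamma-1)C\le\delta$. Put $\varepsilon=\min\{\delta,\gamma/CC_1\}$, and let $\eta$ correspond to $\varepsilon$. Define
$$\rho=(2C)^{-\ell}R,\qquad C_2=2C_1C^\ell(2C)^\ell,\qquad \sigma_j=\rho\,e^{-\gamma j}/\beta_{0,j}\quad(0\le j\le\tau).$$

**Lemma 3.3.** *If $R$ is sufficiently small, then for all $0\le j\le\tau$,*
$$B(x_j,C_2\sigma_j)\subset f^j\bigl(B(x,2C_1C_2\rho)\bigr). \tag{3.3}$$
*Moreover, $\max_j\sigma_j\to0$ as $R\to0$, uniformly in $x$ and $\lambda$.*

*Proof.* Suppose that $C_1C_2\sigma_i\le\eta$ for all $i\le j$. For small $R$ this holds with $j=0$. Let $|w_j|\le C_2\sigma_j$, and put $w_i=\Phi_i(w_{i+1})$. By Lemma A.2(i) and downward induction,
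$$|w_i|\le C_1e^{\gamma(j-i)}\beta_{i,j}C_2\sigma_j=C_1C_2\sigma_i\le\eta .$$
This gives (3.3) for $j$, and hence $\sigma_j^{\,n}\le\mathrm{const}\cdot\omega(2C_1C_2\rho)$. For small $R$ it follows that $C_1C_2\sigma_j\le\eta/C$. Since $\sigma_{j+1}\le C\sigma_j$, the induction continues. The volume bound also gives the last statement. ∎

Put $T=\tau+\ell$. The ball $B(x_T,\sigma_\tau)$ lies in $f^\ell(B(x_\tau,C^\ell\sigma_\tau))$, hence in $f^T(W)$. By Lemma 2.3 there is $w_T$ with $|w_T|=\sigma_\tau$ and $\exp_{x_T}w_T\in\mathsf L_f(x_T)$.

Lemma A.1 extends $w_T$ to a $\delta$-string $w_T,\dots,w_\tau$ with $t(w_\tau)\ge\kappa|w_\tau|$. Continue this string by
$$w_i=e^\gamma A_iw_{i+1},\qquad 0\le i<\tau,$$
and set $v=w_0$. By the choice of $\gamma$, the whole sequence is a $\delta$-string. Consecutive norms in a $\delta$-string differ by a factor of at most $2C$. Therefore
$$\lambda(v)=e^{\gamma\tau}\beta_{0,\tau}\,t(w_\tau)=\rho\,\frac{t(w_\tau)}{\sigma_\tau}\in\bigl[\kappa(2C)^{-2\ell}R,\ R\bigr].$$

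For $i\le\tau$, Lemma A.2(i) gives $|w_i|\le C_1(2C)^\ell\sigma_i$. For $\tau\le i\le T$ we have $|w_i|\le(2C)^\ell\sigma_\tau$, so $f^{\tau-i}$ maps $B(x_i,2|w_i|)$ into $B(x_\tau,C_2\sigma_\tau)$. By Lemma 3.3,
$$B(x_i,2|w_i|)\subset f^i\bigl(B(x,2C_1C_2R)\bigr),\qquad 0\le i\le T. \tag{3.4}$$
These balls are pairwise disjoint. For small $R$, all the norms $|w_i|$ are at most $\min\{\eta,\delta_0\}$. Moreover,
$$|\Phi_i(w_{i+1})-w_i|\le2\delta|w_{i+1}|\le4C\delta|w_i|=\delta_0|w_i|/2 .$$

Apply (P) with $r=|w_i|/2$ for $0\le i<T$, and let $h\in\mathcal N$ be the product of the resulting maps. Then $h$ fixes every $x_j$, and $f\circ h$ maps $\exp_{x_i}w_i$ to $\exp_{x_{i+1}}w_{i+1}$. Together with (3.4) this gives (i)–(iii).

In both cases we may take $c=\kappa(2C)^{-2\ell}$ and $\Lambda=\max\{2C_1C_2,\,2+\nu_2\}$. This proves Proposition 3.1. ∎

## 4 Chains of links

**Theorem 4.1.** *Every $f\in\mathcal R_0\subset\mathrm{Diff}^1(M)$ has the joining property.*

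Fix $B$, $U$, $V_0$, $V_1$ and $\mathcal U$ as in Definitions 2.1 and 2.6. Choose $\mathcal N$ such that $h_1^{-1}\circ f\circ h_2\circ h_3\in\mathcal U$ for all $h_1,h_2,h_3\in\mathcal N$. Choose $c$ and $\Lambda$ such that Proposition 3.1 holds for both $f$ and $f^{-1}$.

Let $a\in V_0$ be regular, and let $\{|z-b|\le2r\}$ be a closed ball in $V_1$. We may assume $a\notin V_1$. In the chart of $B$ define
$$\phi(z)=|a-b|-|z-b|,\qquad S=\{r\le|z-b|\le3\},\qquad \phi_j=\phi\circ f^{-j}.$$
The chain will increase $\phi$ until it reaches $V_1$.

### 4.1 Sliding along level sets

A link from Proposition 3.1 gains at least $cR$ in height, but its perturbation occupies a ball of radius $\Lambda R$. The following lemma supplies the room needed between consecutive links.

**Lemma 4.2.** *Let $\psi$ be a smooth increasing diffeomorphism of $\mathbb R$ such that $\psi-\mathrm{id}$ is periodic. There is $N\ge1$ with the following property. Given $\epsilon>0$, for all sufficiently small $H>0$ there is $h^0\in\mathcal N$, supported in $\bigcup_{0\le j<N}f^j(B)$, such that $G=(f\circ h^0)^N$ satisfies*
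$$\bigl|\phi_N(Gz)/H-\psi(\phi(z)/H)\bigr|\le\epsilon,\qquad z\in S .$$
*Moreover, $h^0\to\mathrm{id}$ uniformly as $H\to0$.*

*Proof.* Put $\psi_s=(1-s)\,\mathrm{id}+s\psi$ and $\alpha_j=\psi_{(j+1)/N}\circ\psi_{j/N}^{-1}-\mathrm{id}$. The functions $\alpha_j$ are periodic, and $\|\alpha_j'\|_\infty=O(1/N)$.

The function $\phi_j$ is $C^1$ and has no critical points on $f^j(B\smallsetminus\{b\})$. Given $\epsilon'>0$, choose a smooth vector field $Y_j$ with compact support in this set such that $|Y_j|\,|d\phi_j|\le2$ everywhere and $|d\phi_j(Y_j)-1|\le\epsilon'$ near $f^j(S)$. Define
$$h_j(y)=\exp_y\bigl(H\,\alpha_j(\phi_j(y)/H)\,Y_j(y)\bigr).$$
The derivative of $h_j$ differs from the identity by $\alpha_j'\,Y_j\otimes d\phi_j+O(H)$. Hence there is $N$, independent of $\epsilon'$, such that $h_j\in\mathcal N$ for $0\le j<N$ and all small $H$. Let $h^0$ be the product of the $h_j$.

Near $f^j(S)$ we have
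$$\phi_{j+1}(fh_jy)/H=(\mathrm{id}+\alpha_j)(\phi_j(y)/H)+O(\epsilon')+o(1)\qquad(H\to0).$$
The $N$ maps $\mathrm{id}+\alpha_j$ are Lipschitz, and their composition is $\psi$. Choosing first $\epsilon'$ and then $H$ small proves the estimate. ∎

### 4.2 Construction of the chain

Put $P=10\Lambda$, $I=[-c/16,c/16]$ and $J=[c/4,3]$. Choose $\psi$ with $\psi(t+P)=\psi(t)+P$ and
$$\psi(-\tfrac c{16})=\tfrac c8,\qquad\psi(\tfrac c{16})=4,\qquad\psi(\tfrac c4)=P-\tfrac c{16},\qquad\psi(3)=P+\tfrac c{16}.$$
These values are compatible with monotonicity, and they give
$$\psi(I)\supset J,\qquad\psi(J)=I+P. \tag{4.1}$$
Apply Lemma 4.2 with $\epsilon=c/32$, and let $H$ be small. Define the heights $\zeta^-=\phi/H$ on $B$ and $\zeta^+=\phi_N/H$ on $f^N(B)$.

For $x\in f^N(S)$ we use Proposition 3.1 with $W=f^N(B)$, $R=H/|d\phi_N(x)|$ and $\lambda=d\phi_N(x)/|d\phi_N(x)|$. We call the resulting point $y=\exp_xv$ the *forward step* from $x$. Since $\phi_N$ is $C^1$ near $f^N(S)$, for small $H$ we have
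$$\tfrac c2\le\zeta^+(y)-\zeta^+(x)\le2,\qquad|\zeta^+-\zeta^+(x)|\le2\Lambda\ \text{ on }B(x,\Lambda R). \tag{4.2}$$
The *backward step* from a point of $S$ is defined in the same way, using $f^{-1}$, $W=B$ and $\phi$. It satisfies (4.2) with $\zeta^-$ in place of $\zeta^+$.

Start with $p_0=a$. Suppose that $p_k\notin V_1$ is a regular point with $|\zeta^-(p_k)-kP|\le c/8$. We proceed as follows.

**(i)** Let $z_k$ be the backward step from $p_k$. Then $\zeta^-(z_k)\in J+kP$. By (4.1) and Lemma 4.2, $|\zeta^+(Gz_k)-(k+1)P|\le3c/32$.

**(ii)** Choose a regular point $x_{k+1}$ close to $Gz_k$, with $|\zeta^+(x_{k+1})-(k+1)P|\le c/8$.

**(iii)** Let $y_{k+1}$ be the forward step from $x_{k+1}$. Then $\zeta^+(y_{k+1})-(k+1)P\in[3c/8,\,2+c/8]$. By Lemma 4.2, $\psi(\zeta^-(G^{-1}y_{k+1}))\in J+(k+1)P$. So (4.1) gives $\zeta^-(G^{-1}y_{k+1})\in I+(k+1)P$.

**(iv)** Choose a regular point $p_{k+1}$ close to $G^{-1}y_{k+1}$, with $|\zeta^-(p_{k+1})-(k+1)P|\le c/8$.

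We have $2r<|p_k-b|\le2+H$. All points in (i)–(iv) are within $o(1)$ of $p_k$ or of $f^Np_k$ as $H\to0$. Hence they lie in $S$ or in $f^N(S)$, and the construction is legitimate. Since $\phi$ is bounded, the process stops at some $p_m\in V_1$.

The $\zeta^-$-heights of the points $p_k$ and $z_k$ differ pairwise by at least $c/2$. So their mutual distances are at least a fixed multiple of $H$. If the approximations in (ii) and (iv) are close enough, then (P) gives $\xi\in\mathcal N$, supported in $B$, with
$$G\xi(z_k)=x_{k+1},\qquad G\xi(p_{k+1})=y_{k+1},\qquad 0\le k<m. \tag{4.3}$$

### 4.3 Proof of Theorem 4.1

By (4.2) and the choice of $P$, the balls $B(x_k,\Lambda R)$ used in the forward steps are pairwise disjoint subsets of $f^N(B)$. Their perturbations therefore have disjoint supports. Let $h^+\in\mathcal N$ be their product. It is supported in finitely many of the sets $f^j(B)$ with $j\ge N$.

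In the same way, the backward steps give $h^-\in\mathcal N$, supported in finitely many of the sets $f^{-j}(B)$ with $j\ge0$. Define
$$g=(h^-)^{-1}\circ f\circ(h^+h^0)\circ\xi .$$
Since $h^+$ and $h^0$ have disjoint supports, $g\in\mathcal U$. Each perturbation preserves every $f^j(B)$. Consequently:

- $g^N=G\xi$ on $B$;
- $g=f\circ h^+$ on $f^j(B)$ for $j\ge N$;
- $g^{-1}=f^{-1}\circ h^-$ on $f^{-j}(B)$ for $j\ge0$.

Let $T$ be large. Then $g=f$ on a neighborhood of $f^T(\operatorname{cl}U)$. The forward $g$-orbits of $x_k$ and $y_k$ stay in the iterates of the $k$th ball, so they meet only the $k$th factor of $h^+$. Proposition 3.1 gives
$$g^Tx_k=f^Tx_k,\qquad g^Ty_k\in\mathsf L_f(f^Tx_k)\cap f^T(U).$$
By Lemma 2.5 and transitivity, $x_k\rightsquigarrow_gy_k$. The same argument for $f^{-1}$ gives $p_k\rightsquigarrow_gz_k$. Using (4.3) we obtain
$$p_k\rightsquigarrow_gz_k\rightsquigarrow_gx_{k+1}\rightsquigarrow_gy_{k+1}\rightsquigarrow_gp_{k+1}.$$
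Hence $a\rightsquigarrow_gp_m$, with $a\in V_0$ and $p_m\in V_1$. ∎

## 5 First integrals and recurrence

### 5.1 Diffeomorphisms

**Theorem 5.1.** *For a generic $f\in\mathrm{Diff}^1(M)$, every invariant function $F$ is constant on each chain class and locally constant on $M\smallsetminus\partial\,\mathsf{CR}(f)$. In particular, $f$ has no first integral.*

*Proof.* By Theorem 4.1 and Proposition 2.7, $F$ is locally constant off $\mathsf{CR}(f)$.

Bonatti and Crovisier [3, Sect. 1.2.1] prove the following for generic $f$. If there are $\varepsilon$-pseudo-orbits from $x$ to $y$ for every $\varepsilon>0$, then every neighborhood of $x$ has a forward iterate that meets any given neighborhood of $y$. By continuity, $F(x)=F(y)$ in this case. So $F$ is constant on each class.

By Section 2.1(ii), $F$ is then constant on each component of $\operatorname{int}\mathsf{CR}(f)$. Finally, the boundary of the closed set $\mathsf{CR}(f)$ is nowhere dense. ∎

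**Theorem 5.2.** *Let $F$ be an invariant function of a generic $f\in\mathrm{Diff}^1(M)$. For all but countably many $t\in F(M)$, the set $F^{-1}(t)$ is a union of aperiodic classes, one of which has dimension $n-1$. In particular, $F$ is constant unless $f$ has uncountably many aperiodic classes of dimension $n-1$.*

*Proof.* By Theorem 5.1, $F$ takes countably many values on $M\smallsetminus\partial\,\mathsf{CR}(f)$. By the Kupka–Smale theorem, $f$ has countably many periodic points. Exclude the values of $F$ on these two sets, as well as $\min F$ and $\max F$.

For any other $t\in F(M)$, the level set lies in $\partial\,\mathsf{CR}(f)$ and is a union of aperiodic classes. It separates $M$, so its dimension is at least $n-1$, cf. [9, Thm. IV.4]. Its projection to the zero-dimensional space of classes is a closed map. By [9, Thm. VI.7], some fiber has dimension at least $n-1$. This class has empty interior, so its dimension is exactly $n-1$, cf. [9, Thm. IV.3]. ∎

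### 5.2 Flows with a cross-section

Let $\Sigma$ be a closed, connected hypersurface of $M$. Let $\mathfrak X_\Sigma$ be the open set of $C^1$ vector fields that are transverse to $\Sigma$ and whose orbits all meet $\Sigma$ in forward and in backward time.

**Theorem 5.3.** *For a generic $X\in\mathfrak X_\Sigma$, every continuous function that is constant on orbits is locally constant on an open and dense set.*

*Proof.* The return map $\Pi\colon\mathfrak X_\Sigma\to\mathrm{Diff}^1(\Sigma)$ is continuous. We claim that preimages of dense sets are dense.

Smooth vector fields are dense, so let $X$ be smooth. Choose a flow box $\Sigma\times[0,s_0]$ in which $X=\partial_s$. For $h$ close to the identity in $\mathrm{Diff}^1(\Sigma)$, put
$$h_s(z)=\exp_z\bigl(\chi(s)\exp_z^{-1}h(z)\bigr),$$
where $\chi$ is smooth, equal to $0$ near $0$ and equal to $1$ near $s_0$. The field $\partial_s+(\partial_sh_s)\circ h_s^{-1}$, extended by $X$, is $C^1$-close to $X$ and has return map $\Pi(X)\circ h$. This proves the claim.

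It follows that preimages of residual sets are residual. Apply Theorem 5.1 to the restriction of the function to $\Sigma$, and saturate by the flow. ∎

### 5.3 Homeomorphisms

**Theorem 5.4.** *If $n\ge2$, then every invariant function of a generic $f\in\mathrm{Homeo}(M)$ is constant.*

*Proof.* We first verify the joining property for $f\in\mathcal R_0$. Work in the chart of $B$. Take distinct points $a\in V_0$ and $b\in V_1$, and let $m$ be large. Put $e=(b-a)/m$ and $a_k=a+ke$ for $0\le k\le m$. By Lemma 2.3 we can choose:

- a regular point $x_k$ and a point $y_k\in\mathsf L_f(x_k)\smallsetminus\{x_k\}$, both within $|e|/8$ of $a_k-e/4$;
- a regular point $p_k$ and a point $z_k\in\mathsf L_{f^{-1}}(p_k)\smallsetminus\{p_k\}$, both within $|e|/8$ of $a_k+e/4$.

Since $n\ge2$, the compactly supported homeomorphisms of a ball act transitively on ordered pairs of distinct points. Let $\xi_1$ be supported in the balls of radius $|e|/2$ around the points $a_k$, with $\xi_1(p_k)=y_k$ and $\xi_1(z_k)=z_k$. Let $\xi_2$ be supported in the balls of radius $|e|/2$ around the points $a_k+e/2$, $k<m$, with $\xi_2(z_k)=x_{k+1}$ and $\xi_2(y_{k+1})=y_{k+1}$.

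Then $g=f\circ\xi_2\circ\xi_1$ tends to $f$ as $m\to\infty$. Lemma 2.5 with $T=1$, applied to $f$ and to $f^{-1}$, gives
$$p_k\rightsquigarrow_gz_k\rightsquigarrow_g gz_k=fx_{k+1}\rightsquigarrow_gfy_{k+1}=gp_{k+1}\rightsquigarrow_gp_{k+1}.$$
For large $m$ we have $p_0\in V_0$ and $p_m\in V_1$. This proves the joining property.

By Proposition 2.7, invariant functions of a generic $f$ are locally constant off $\mathsf{CR}(f)$. Akin, Hurley and Kennedy [1] prove that $\mathsf{CR}(f)$ is a Cantor set for a generic homeomorphism of $M$. Since $n\ge2$, its complement is dense and connected, cf. [9, Thm. IV.4]. Hence every invariant function is constant. ∎

### 5.4 Discussion

**Remark 5.5.** The condition $n\ge2$ in Theorem 5.4 is necessary. For a generic orientation-preserving homeomorphism of the circle, $\mathsf{CR}(f)$ is a Cantor set of periodic points. Collapsing its gaps gives a circle homeomorphism of finite order, which has non-constant invariant functions.

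**Remark 5.6.** Our perturbations are supported on wandering orbits and leave the chain classes intact. So they cannot remove the classes described in Theorem 5.2. We do not know whether a $C^1$-generic diffeomorphism can have uncountably many aperiodic classes of dimension $n-1$. A negative answer would make all invariant functions constant.

**Remark 5.7.** For a flow without a cross-section, the argument of Lemma 2.3 applied to a flow box may yield only links along the flow direction. These carry no information about invariant functions. This is why Theorem 5.3 assumes a cross-section.

## A Estimates for strings

Let $A_k$ be linear maps of the form (3.1) with $\|A_k^{\pm1}\|\le C$. Note that $A_k$ acts on slopes by $s\mapsto E_ks+q_k$.

**Lemma A.1.** *Let $0<\delta\le1/2C$. There are $\ell\ge2$ and $\kappa\in(0,1)$, depending only on $C$ and $\delta$, with the following property. If $\|E_{\tau,\tau+\ell}\|>\frac12$, then every $w_{\tau+\ell}\ne0$ starts a $\delta$-string $w_{\tau+\ell},\dots,w_\tau$ with $t(w_\tau)\ge\kappa|w_\tau|$.*

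*Proof.* Put $\theta=\delta/3C$ and $\mu=\delta/2C$. Choose $\ell$ such that
$$(1+\mu\theta)^{\ell-2}\,\frac{\mu}{2C^2}\ge\frac2\theta ,$$
and put $\kappa=\theta C^{-2\ell}$.

Suppose first that some $\delta$-string from $w_{\tau+\ell}$ reaches $w_{k+1}$, with $k\ge\tau$, and that $w'=A_kw_{k+1}$ satisfies $t(w')\ge-\theta|w'|$. Then $w_k=w'+(0,3\theta|w'|)$ extends the string, and $t(w_k)\ge\theta|w_k|$. Continuing with the linear maps gives $t(w_\tau)\ge\kappa|w_\tau|$.

Suppose now that this never happens. Then, along every $\delta$-string from $w_{\tau+\ell}$, the vectors $A_kw_{k+1}$ have negative last coordinate and slopes of norm less than $1/\theta$. For $\tau\le k<\tau+\ell$, let $s_k$ and $t_k$ be the slope and the last coordinate of $A_{k,\tau+\ell}w_{\tau+\ell}$.

Since $\|E_{\tau+\ell-1}\|\le C^2$, there is a unit vector $u_0$ with $|E_{\tau,\tau+\ell-1}u_0|\ge1/2C^2$. Define
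$$e_{\tau+\ell-1}=\mu u_0,\qquad e_k=(1+\mu\theta)E_ke_{k+1},$$
and let $w_k$ have slope $s_k+e_k$ and last coordinate $t_k$.

We show by downward induction that $(w_k)$ is a $\delta$-string. The first error is $\mu|t_{\tau+\ell-1}|\le\delta|w_{\tau+\ell}|$. At each later step $A_kw_{k+1}$ has slope $s_k+E_ke_{k+1}$, so $|E_ke_{k+1}|<2/\theta$. Therefore
$$|w_k-A_kw_{k+1}|=|t_k|\,\mu\theta\,|E_ke_{k+1}|\le2\mu|t_k|\le\delta|w_{k+1}| .$$
At the last step this gives $|E_\tau e_{\tau+1}|<2/\theta$. On the other hand, $|E_\tau e_{\tau+1}|\ge(1+\mu\theta)^{\ell-2}\mu/2C^2$, which contradicts the choice of $\ell$. ∎

**Lemma A.2.** *Suppose that $\|E_{i,i+\ell}\|\le\frac12$ for all $0\le i<\tau$. Put $\Gamma=2\ell C^{2\ell}$ and $C_1=1+\Gamma(1+C^2)$. For $0\le i\le j\le\tau$, with $j$ finite, the following hold.*

**(i)** *$\|A_{i,j}\|\le C_1\beta_{i,j}$. If $\gamma>0$ and $\varepsilon\le\gamma/CC_1$, then every $\varepsilon$-string satisfies $|w_i|\le C_1e^{\gamma(j-i)}\beta_{i,j}|w_j|$.*

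**(ii)** *Let $\nu\ge0$ and $\nu'=\Gamma(\nu+C^2+1)$. If $\varepsilon$ is small enough in terms of $\nu$, $C$ and $\ell$, then every $\varepsilon$-string with $w_j\in\mathcal C(\nu)$ has $w_i\in\mathcal C(\nu')$.*

*Proof.* Splitting products into blocks of length $\ell$ gives $\sum_{k=i}^j\|E_{i,k}\|\le\Gamma$.

**(i)** The bound on $A_{i,j}$ follows from
$$A_{i,j}(u,t)=\beta_{i,j}\Bigl(E_{i,j}u+t\sum_{k=i}^{j-1}E_{i,k}q_k,\ t\Bigr).$$
For an $\varepsilon$-string we have
$$w_i=A_{i,j}w_j+\sum_{k=i}^{j-1}A_{i,k}(w_k-A_kw_{k+1}).$$
Thus the numbers $r_k=|w_k|/\beta_{k,j}$ satisfy $r_i\le C_1r_j+\gamma\sum_{k=i+1}^jr_k$. By induction, $r_i\le C_1(1+\gamma)^{j-i}r_j$.

**(ii)** We may assume $w_j\ne0$, and we argue by downward induction. If $w_{k+1}\in\mathcal C(\nu')\smallsetminus\{0\}$, then $|w_k-A_kw_{k+1}|\le\varepsilon(1+\nu')\,t(w_{k+1})$. For small $\varepsilon$ it follows that $t(w_k)>0$, and that the slopes satisfy $|s_k-E_ks_{k+1}-q_k|\le1$. Summing these relations gives
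$$|s_i|\le\|E_{i,j}\|\,\nu+(C^2+1)\sum_{k=i}^{j-1}\|E_{i,k}\|\le\nu' .\qquad∎$$
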